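# Onn's conjecture at all levels in large residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf G$ be an affine group scheme of finite type over $\mathbb Z$, and let $O$ be a complete discrete valuation ring with finite residue field of characteristic $p$. We prove that the character degrees of $\mathbf G(O/\pi^r)$, with multiplicities, depend only on $r$ and the residue field, once $p$ exceeds a bound **independent of $r$**. This answers a question of Berman, Derakhshan, Onn and Paajanen. We also prove Onn's conjecture for all finite modules of a given rank outside finitely many residue characteristics. As a consequence, representation zeta functions of Chevalley groups over $\mathbb F_q[[t]]$ are virtually rational for large $p$.

## 1. Introduction

Let $O$ be a complete discrete valuation ring with uniformiser $\pi$ and finite residue field $k$ of characteristic $p$. Put $O_r=O/\pi^r$. For a finite or profinite group $\Gamma$, let $\zeta_\Gamma(s)=\sum_\chi\chi(1)^{-s}$, summed over the continuous irreducible complex characters. Two finite groups have the same zeta function exactly when their complex group algebras are isomorphic.

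We consider two problems.

* **Onn's conjecture** [On, §1.2, weak version]. For every partition $\lambda$, the group algebra of $G_\lambda(O)=\operatorname{Aut}_O(\bigoplus_i O_{\lambda_i})$ depends only on $\lambda$ and $|k|$. These groups include $\mathrm{GL}_n(O_r)$.
* **The question of Berman, Derakhshan, Onn and Paajanen** [BDOP]. For a Chevalley group $\mathbf G$ and all sufficiently large $p$, does $\zeta_{\mathbf G(O)}$ depend only on $|k|$?

### Previous results

*Small rank, all levels.* Independence of $O$ is known for $\mathrm{SL}_2$ with $p$ odd [JZ] and for partitions with two parts [On]. It is known for $\mathrm{GL}_3,\mathrm{SL}_3,\mathrm{GU}_3,\mathrm{SU}_3$ with $p>3$ by Onn, Prasad and Singla [OPS], extending [AKOV].

*Level two.* It is known for $\mathrm{GL}_n(O_2)$ [Si], and for reductive groups over $O_2$ in very good characteristic [SV].

*Fixed level.* For smooth $\mathbf G$, Hadas [Ha] proved $\mathbb C[\mathbf G(W_r(k))]\cong\mathbb C[\mathbf G(k[t]/t^r)]$ for $p>p_0(\mathbf G,r)$. His bound depends on $r$, so it gives no prime at which all levels can be compared.

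*Single invariants.* For Chevalley groups and large $p$, the number of conjugacy classes of $\mathbf G(O_r)$ is independent of $O$ for all $r$ [BDOP]. So is the value $\zeta_{\mathbf G(O)}(2m)$, for $p$ above a bound depending on the positive integer $m$ [AA].

### New results

Let $O,O'$ have isomorphic finite residue fields of characteristic $p$. Each may have positive characteristic, or characteristic zero and arbitrary ramification.

**Theorem A.** *Let $\mathbf G$ be an affine group scheme of finite type over $\mathbb Z$. There is $p_0(\mathbf G)$ such that, if $p>p_0(\mathbf G)$, then*
$$\mathbb C[\mathbf G(O_r)]\cong\mathbb C[\mathbf G(O'_r)]\qquad\text{for every } r\ge1.$$
*The same holds for the unramified unitary groups $\mathrm{GU}_n$ and $\mathrm{SU}_n$.*

**Theorem B.** *For every $n$ there is $p_0(n)$ such that, if $p>p_0(n)$, then $\mathbb C[G_\lambda(O)]\cong\mathbb C[G_\lambda(O')]$ for every partition $\lambda$ with at most $n$ parts.*

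**Corollary C.** *Let $\mathbf G$ be an affine group scheme of finite type over $\mathbb Z$ with $\operatorname{Lie}\mathbf G_{\mathbb Q}$ perfect. For all sufficiently large $p$, the group $\mathbf G(O)$ has finitely many irreducible characters of each degree, and $\zeta_{\mathbf G(O)}$ depends only on $|k|$. Moreover*
$$\zeta_{\mathbf G(O)}(s)=\sum_{i=1}^m n_i^{-s}F_i(p^{-s})$$
*for some positive integers $n_i$ and $F_i\in\mathbb Q(T)$. This includes $O=\mathbb F_q[[t]]$.*

Corollary C answers the question of [BDOP]. For these groups and large $p$, it also answers the rationality question in positive characteristic raised in [SZ, §1.3].

The bounds $p_0$ are not explicit. We do not settle Onn's conjecture for $p\le p_0(n)$, nor its strong version concerning polynomiality in $|k|$. In Theorem A some primes must be excluded, already for $\mathrm{SL}_2$ [HS].

### Method

We use the idea of Martin, Stewart and Topley [MST]. They quantify over all objects of a fixed dimension, transfer the existence of polarisations from characteristic zero, and then induce representations in characteristic $p$. We also quantify over the level $r$, and replace the Lefschetz principle by the Ax–Kochen–Ershov principle.

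The obstacle is that the logarithm, which gives the characters in the orbit method, is not uniformly definable and does not exist over $\mathbb F_q[[t]]$. We show that a linear form composed with the logarithm *is* definable on a subgroup generated by suitable commutators, and that this restriction controls the Clifford theory.

Our polarisations come from Vergne's construction [Di, §1.12], applied to the congruence filtration, in the spirit of Howe [Ho]. The reduction of cocycles to Sylow subgroups in §5 is also used in [JZ] and [SZ].

## 2. Transfer and the general theorem

We use the Denef–Pas language. It has sorts for the valued field, the residue field and the value group, together with the valuation $\operatorname{ord}$ and an angular component map $\operatorname{ac}$. We interpret it in two kinds of fields:

* non-archimedean *local fields* with a chosen uniformiser;
* *test fields* $k((t))$, where $k$ is any field of characteristic zero and $\pi=t$.

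In both cases put $R=O/\pi^r$, and identify the socle $\pi^{r-1}R$ with $k$. *Definable* means defined by a formula that does not depend on the field. The integer $r\geq1$ is a variable of the value sort. A subset of $R^m$ is definable if its preimage in $O^m$ is.

**Lemma 2.1.** *A sentence true in all test fields is true in all local fields of sufficiently large residue characteristic.*

*Proof.* Otherwise take a non-principal ultraproduct of counterexamples with $p\to\infty$. It is henselian, its residue field $k$ has characteristic zero, and its value group is elementarily equivalent to $\mathbb Z$. By Pas's form of the Ax–Kochen–Ershov theorem [Pa], it is elementarily equivalent to $k((t))$. This is a contradiction. ∎

For a finite tuple $\Phi$ of integer polynomials, write $\rho_\Phi(z)=(\operatorname{ac}\Phi(z),\operatorname{ord}\Phi(z))$. Let $z,\xi,\nu$ be variables of the three sorts. We use two facts, valid uniformly in local fields of large residue characteristic ([Pa]; see [BDOP, §§3–4]).

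1. Every formula in $(z,\xi,\nu)$ is equivalent, for some $\Phi$, to a Boolean combination of ring formulas in $(\operatorname{ac}\Phi(z),\xi)$ and Presburger formulas in $(\operatorname{ord}\Phi(z),\nu)$.
2. The volume of a definable set $W(z,\xi,\nu)\subseteq O^m$ is a finite sum of expressions $\sum |k|^{-m-l_1-\dots-l_m}$. Each runs over the $(\eta,l)\in k^j\times\mathbb Z^m$ satisfying a fixed formula in $(\eta,l,z,\xi,\nu)$.

Together they give:

**(V)** For suitable $\Phi$, the volume of $W(z,\xi,\nu)$ depends only on $k,\rho_\Phi(z),\xi,\nu$.

From now on $c$ is a tuple of parameters in $O$, and $\nu$ is a tuple of integers that includes $r$.

**Lemma 2.2.** *Let $W_i(c,\nu,x,\xi)\subseteq R^{m_i}$ be finitely many definable families, with $x\in R^m$ and $\xi\in k^l$. There are $p_0$ and a tuple $\phi$ of integer polynomials with the following property. Suppose two local fields have the same residue field, of characteristic $p>p_0$, and $\rho_\phi(c)=\rho_\phi(c')$. Then for every $\nu$ there is a bijection $\beta:R^m\to R'^m$ such that*
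$$|W_i(c,\nu,x,\xi)|=|W_i(c',\nu,\beta x,\xi)|\quad\text{for all } i,x,\xi.$$

*Proof.* Call the function $(i,\xi)\mapsto|W_i(c,\nu,x,\xi)|$ the profile of $x$. By (V) it depends only on $k$, $\nu$ and $\rho_\Phi(c,\tilde x)$, for suitable $\Phi$ and any lift $\tilde x\in O^m$.

Apply (V) again, to the sets $\{\tilde x:\rho_\Phi(c,\tilde x)=\gamma\}$. Their volumes depend only on $k$, $\gamma$ and $\rho_\phi(c)$, for suitable $\phi$. Summing over the countably many $\gamma$ shows that each profile occurs equally often in $R^m$ and $R'^m$. ∎

Taking some $W_i$ to be empty or a singleton, we can also make $\beta$ preserve finitely many definable subsets of powers of $k$ that depend on $x$.

**Definition.** A *Lie family* consists of definable sets $K\subseteq G\subseteq\mathrm{GL}_n(R)$ and $\mathfrak g\subseteq M_n(R)$, depending on $(c,\nu)$, such that over every test field:

* $G$ is a group, and $K$ is a normal subgroup contained in $1+\pi M_n(R)$;
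* $\mathfrak g$ is an $R$-Lie subalgebra;
* for nilpotent $y\in M_n(R)$, we have $\exp y\in G$ if and only if $y\in\mathfrak g$.

By Lemma 2.1, the first condition also holds over local fields of large residue characteristic.

**Theorem 2.3.** *For each Lie family there are $p_0$ and a tuple $\phi$ of integer polynomials such that, over local fields of residue characteristic $p>p_0$, the function $\zeta_{G/K}$ depends only on $k$, $\nu$ and $\rho_\phi(c)$.*

The proof occupies §§3–6. We first deduce the results of §1.

*Proof of Theorem A.* After inverting finitely many primes, $\mathbf G$ is a smooth closed subgroup scheme of some $\mathrm{GL}_n$. Take $G=\mathbf G(R)$, $K=1$ and $\mathfrak g=\{y:1+\epsilon y\in\mathbf G(R[\epsilon]/\epsilon^2)\}$.

We check the last condition of the definition over a test field. If $\exp y\in G$, the equations of $\mathbf G$ evaluated at $\exp(Ty)$ are polynomials in $T$ that vanish at all integers. They therefore vanish identically, and $y\in\mathfrak g$. Conversely, $y\in\mathfrak g$ gives a left-invariant derivation $\delta$ preserving the ideal of $\mathbf G$. For $F$ in that ideal, $F(\exp y)=\sum_j(\delta^jF)(1)/j!=0$. So Theorem 2.3 applies, with no parameters $c$.

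The unitary groups of $R[\sqrt c]/R$ are the $R$-points of closed subgroup schemes of $\mathrm{GL}_{2n}$ over $\mathbb Z[c]$. They form Lie families by the same argument. Include the polynomial $c$ in $\phi$, and choose a unit $c\in O$ with non-square residue. By fact 1, the solvability of $\rho_\phi(c')=\gamma$ in $O'$ depends only on $k$ and $\gamma$. Hence some $c'\in O'$ has $\rho_\phi(c')=\rho_\phi(c)$. It is again a unit with non-square residue, and Theorem 2.3 applies. ∎

*Proof of Theorem B.* It suffices to treat $\lambda_1\ge\dots\ge\lambda_n\ge1$. Put $\nu=\lambda$, $r=\lambda_1$ and $L=\bigoplus_i\pi^{\lambda_i}R\subseteq\pi R^n$. Let
$$G=\{g:gL=L\},\qquad \mathfrak g=\{y:yL\subseteq L\},$$
and let $K$ be the kernel of the action of $G$ on $R^n/L$. For other values of $\nu$, take the trivial group. This is a Lie family.

Every automorphism of $R^n/L$ lifts to an endomorphism of $R^n$. The lift is invertible because it is invertible modulo $\pi$. Thus $G/K=G_\lambda(O)$. ∎

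*Proof of Corollary C.* For large $p$, smoothness makes $\mathbf G(O)\to\mathbf G(O_r)$ surjective. The number of irreducible characters of $\mathbf G(O)$ of a given degree is then the supremum of the corresponding numbers for the groups $\mathbf G(O_r)$. By Theorem A we may replace $O$ by the Witt ring $W(k)$.

The group $\mathbf G(W(k))$ is compact $p$-adic analytic with perfect Lie algebra. For odd $p$, such a group has finitely many irreducible characters of each degree, and its zeta function has the stated form [JZ, Theorem 1.1]. ∎

## 3. Definable polarisations

Fix a Lie family. Put
$$A=M_n(R),\quad N=n^2,\quad A^*=\operatorname{Hom}_R(A,R),\quad G_a=G\cap(1+\pi^aA).$$
Let $I$ be the group of matrices that are upper unitriangular modulo $\pi$. A bar denotes reduction modulo $\pi$. For group elements, $[g,h]=ghg^{-1}h^{-1}$. We write ${}^gy=gyg^{-1}$.

The next proposition contains everything that we transfer from characteristic zero.

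**Proposition 3.1.** *There are definable families of subgroups $\Sigma_a,H_a,D_a$ $(1\le a\le r)$ and $E_a$ $(1\le a<r)$ of $G$, and of homomorphisms $f=f_X:D_1\to(k,+)$, all depending on $X\in A^*$, with the following properties. They hold over all test fields and all local fields of large residue characteristic. Here $1\le a<r$ and $J_a=\Sigma_{a+1}\cap G_a$.*

**(P1)** *We have $\Sigma_r=G$, $H_r=D_r=1$, $H_a=H_1\cap G_a$ and $H_1\le\Sigma_a\le\Sigma_{a+1}$. Also*
$$E_a=D_{a+1}[J_a,J_a]\le H_{a+1},\qquad D_a=E_a[\Sigma_{a+1},H_a]\le H_a.$$

**(P2)** *For $u\in J_a$, the set $\{f([u,v]):v\in J_a\}$ is $\{0\}$ if $u\in H_a$, and is $k$ otherwise. For $\sigma\in\Sigma_{a+1}$, the set $\{f([\sigma,h]):h\in H_a\}$ is $\{0\}$ if $\sigma\in\Sigma_a$, and is $k$ otherwise.*

**(P3)** *If $D_1(X)=D_1(X')$, then $f_X-f_{X'}$ has image $\{0\}$ or $k$.*

**(P4)** *Let $(U,V,W)$ be the triple $(D_{a+1},E_a,H_{a+1})$ or $(E_a,D_a,H_a)$ attached to $X$. There are $Y_1,\dots,Y_N\in A^*$ such that each $X_\mu=X+\sum\mu_iY_i$, $\mu\in R^N$, has the same triple. Moreover, the maps $l_i=(f_{X+Y_i}-f_X)|_V$ satisfy*
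$$f_{X_\mu}|_V=f_X|_V+\sum_i\bar\mu_il_i,\qquad\bigcap_i\ker l_i=U.$$

**(P5)** *There are $y_1,\dots,y_N\in A$ such that*
$$\kappa(\sigma)=\bigl(\bar\sigma,\ (X(\sigma^{-1}y_i\sigma-y_i))_{i}\bigr)$$
*maps $\Sigma_1$ into $k^{2N}$, and its non-empty fibres are the cosets of $H_1$.*

**(P6)** *If $g\in\mathrm{GL}_n(R)$ and $P=\Sigma_1\cap gIg^{-1}$, then every element of $[P,P]$ is a product of $N$ commutators of elements of $P$.*

In §§3.1–3.4 we work over a test field.

### 3.1. Bounded generation

The ring $R$ is a self-injective local principal ideal ring. Every submodule of $A$ or $A^*$ is generated by $N$ elements. By Nakayama's lemma, **any sum of submodules of $A$ is the sum of at most $N$ of them**.

A *Lie subgroup* is a group $\exp\mathfrak p$, where $\mathfrak p$ is an $R$-Lie subalgebra of a nilpotent associative subalgebra of $A$. We use three standard facts.

* **(L1)** If $\mathfrak a,\mathfrak b\subseteq\pi A$ are Lie subalgebras with $[\mathfrak a,\mathfrak b]\subseteq\mathfrak b$, then $\exp(\mathfrak a+\mathfrak b)=\exp\mathfrak a\cdot\exp\mathfrak b$.
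* **(L2)** For a submodule $\mathfrak q$ with $[\mathfrak p,\mathfrak p]\subseteq\mathfrak q\subseteq\mathfrak p$, the logarithm induces a homomorphism $\exp\mathfrak p\to\mathfrak p/\mathfrak q$ with kernel $\exp\mathfrak q$.
* **(L3)** For nilpotent $y$ and a submodule $\mathfrak u\subseteq A$, the element $\exp y$ stabilises $(\mathfrak u,X|_{\mathfrak u})$ if and only if $[y,\mathfrak u]\subseteq\mathfrak u\cap\ker X$.

The first two follow from the Campbell–Hausdorff formula. For the third, each of $\operatorname{ad}y$ and $\operatorname{Ad}(\exp y)-1$ is a polynomial without constant term in the other.

**Lemma 3.2.** *Let $P=\exp\mathfrak p$ be a Lie subgroup.*

(a) *We have $[P,P]=\exp[\mathfrak p,\mathfrak p]$, and each element of this group is a product of $N$ commutators.*

(b) *Let $P\trianglelefteq\Sigma\le\mathrm{GL}_n(R)$, and put $[\Sigma,\mathfrak p]=\sum_{\sigma\in\Sigma}(\operatorname{Ad}\sigma-1)\mathfrak p$. Then $[\Sigma,P]=\exp[\Sigma,\mathfrak p]$, and each element of this group is a product of $2N$ commutators $[\sigma,h]$ with $\sigma\in\Sigma$, $h\in P$.*

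*Proof.* (a) We adapt Serre's argument for pro-$p$ groups. Let $e_1,\dots,e_N$ generate the module $\mathfrak p$. Let $\mathfrak p_j$ be its lower central series, and put $P_j=\exp\mathfrak p_j$. Then $\mathfrak p_{j+1}=\sum_i[e_i,\mathfrak p_j]$ and $[P,P_j]\le P_{j+1}$.

Let $u\in P_2$, and suppose $u\equiv\prod_i[\exp e_i,h_i]$ modulo $P_{j+1}$. For $j=1$ this holds with all $h_i=1$. Replacing $h_i$ by $h_i\exp y_i$, with $y_i\in\mathfrak p_j$, multiplies the product by $\exp\sum_i[e_i,y_i]$ modulo $P_{j+2}$. This is an arbitrary element of $P_{j+1}/P_{j+2}$. Induction and nilpotence finish the proof.

(b) By (L3), $[\Sigma,\mathfrak p]$ contains $[\mathfrak p,\mathfrak p]$. Indeed, $\operatorname{ad}y$ is divisible by $\operatorname{Ad}(\exp y)-1$. By (a) and (L2), the logarithm identifies $P/[P,P]$ with $\mathfrak p/[\mathfrak p,\mathfrak p]$. It sends $[\sigma,\exp y]$ to ${}^\sigma y-y$. Since $[\Sigma,\mathfrak p]$ is a sum of $N$ of the modules $(\operatorname{Ad}\sigma-1)\mathfrak p$, the assertion follows from (a). ∎

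### 3.2. The construction

For $1\le a\le r$ put $\mathfrak g_a=\mathfrak g\cap\pi^aA=\log G_a$. Let $B(y,z)=X([y,z])$ on $\mathfrak g_1$, and take orthogonal complements inside $\mathfrak g_1$. The modules $\mathfrak s_a=\mathfrak g_a^\perp$ form an increasing chain of Lie subalgebras. Define
$$\mathfrak h_a=\sum_{a\le b\le r}\mathfrak g_b\cap\mathfrak s_b,\qquad \mathfrak j_a=\sum_{a\le b<r}\mathfrak g_b\cap\mathfrak s_{b+1}.$$
Thus $\mathfrak h_r=\mathfrak j_r=0$.

**Lemma 3.3.** *For $a<r$:*

(a) *$B(\mathfrak h_a,\mathfrak h_a)=0$ and $\mathfrak h_a\cap\mathfrak g_{a+1}=\mathfrak h_{a+1}$.*

(b) *$\pi\mathfrak j_a+[\mathfrak j_a,\mathfrak j_a]\subseteq\mathfrak h_{a+1}\subseteq\mathfrak h_a\subseteq\mathfrak j_a$.*

(c) *$\mathfrak g_a\cap\mathfrak h_{a+1}^\perp=\mathfrak j_a$ and $\mathfrak j_a\cap\mathfrak j_a^\perp=\mathfrak h_a$.*

*Proof.* For $b\le b'$ we have $B(\mathfrak s_b,\mathfrak g_{b'})=0$. Also $\mathfrak h_a\cap\mathfrak g_{a+1}=(\mathfrak g_{a+1}\cap\mathfrak s_a)+\mathfrak h_{a+1}=\mathfrak h_{a+1}$. This proves (a).

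Part (b) follows from $\pi\mathfrak g_b\subseteq\mathfrak g_{b+1}$ and
$$[\mathfrak g_b\cap\mathfrak s_{b+1},\ \mathfrak g_{b'}\cap\mathfrak s_{b'+1}]\subseteq\mathfrak g_{b'+1}\cap\mathfrak s_{b'+1}\qquad(b\le b').$$

For (c), the form $B$ identifies $\mathfrak g_a/(\mathfrak g_a\cap\mathfrak s_a)$ with its $R$-dual, by comparison of lengths. So an element orthogonal to $\mathfrak g_a\cap\mathfrak s_a$ pairs with $\mathfrak g_a$ in the same way as some element of $\mathfrak g_a$. Hence $(\mathfrak g_a\cap\mathfrak s_a)^\perp=\mathfrak g_a+\mathfrak s_a$.

We show $\mathfrak h_a^\perp=\mathfrak s_a+\mathfrak j_a$ by downward induction. This is clear for $a=r$. The case $a+1$ and the modular law give
$$\mathfrak g_a\cap\mathfrak h_{a+1}^\perp=(\mathfrak g_a\cap\mathfrak s_{a+1})+\mathfrak j_{a+1}=\mathfrak j_a,$$
$$\mathfrak h_a^\perp=(\mathfrak g_a+\mathfrak s_a)\cap\mathfrak h_{a+1}^\perp=\mathfrak s_a+\mathfrak j_a.$$
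Thus $\mathfrak j_a$ is the orthogonal complement of $\mathfrak h_a$ in $\mathfrak g_a$. Since $\mathfrak h_a$ contains the radical of $B|_{\mathfrak g_a}$, taking complements again gives $\mathfrak g_a\cap\mathfrak j_a^\perp=\mathfrak h_a$. ∎

Put $H_a=\exp\mathfrak h_a$, and let $\Sigma_a$ be the stabiliser of $(\mathfrak h_a,X|_{\mathfrak h_a})$ in $G$. Lemma 3.3 and (L3) give
$$H_a=H_1\cap G_a,\qquad H_1\le\Sigma_a\le\Sigma_{a+1},\qquad J_a=\exp\mathfrak j_a.$$
The group $\Sigma_{a+1}$ normalises $\mathfrak j_a$. It preserves $B|_{\mathfrak j_a}$, because $[\mathfrak j_a,\mathfrak j_a]\subseteq\mathfrak h_{a+1}$. It therefore normalises the radical $\mathfrak h_a$, and
$$\Sigma_a=\{\sigma\in\Sigma_{a+1}:X({}^\sigma y-y)=0\text{ for all }y\in\mathfrak h_a\}.\tag{1}$$

Define $D_a$ and $E_a$ by the recursion in (P1). The inclusions stated there now follow. By Lemma 3.2, the groups $[J_b,J_b]$ and $[\Sigma_{b+1},H_b]$ are Lie subgroups. They are normal in $H_1$, so their logarithms are ideals of $\mathfrak h_1$. By (L1), $D_a$ and $E_a$ are Lie subgroups, and each is a product of at most $N$ of these groups.

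By (L2), $X\circ\log$ is a homomorphism on $H_1$. Let $f$ be its restriction to $D_1$. For $u,v\in J_a$, $\sigma\in\Sigma_{a+1}$ and $h\in H_a$,
$$f([u,v])=B(\log u,\log v),\qquad f([\sigma,h])=X({}^\sigma\!\log h-\log h).\tag{2}$$
The first equality holds because the higher Campbell–Hausdorff terms lie in $[\mathfrak j_a,\mathfrak h_{a+1}]\subseteq\ker X$. The second holds because $X\circ\log$ is a homomorphism on $H_a$.

Both right-hand sides of (2) depend on the logarithms **only modulo $\mathfrak h_{a+1}$**. Since $\pi\mathfrak j_a\subseteq\mathfrak h_{a+1}$, they are killed by $\pi$. Hence $f$ takes values in the socle $k$.

### 3.3. Definability

The modules $\mathfrak g_b$ and $\mathfrak s_b$ are definable, with $b$ as a variable. So are $\mathfrak h_a$ and $\mathfrak j_a$, since only $N$ summands are needed and we may quantify over their indices. Hence $\Sigma_a$ and $J_a$ are definable.

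Let $S_b$ be the stabiliser of $X|_{\mathfrak g_b}$ in $G$, a definable group. By (L3), $G_b\cap S_{b'}=\exp(\mathfrak g_b\cap\mathfrak s_{b'})$. By (L1):

* $H_a$ is the set of products of $N$ elements of $\bigcup_{a\le b\le r}G_b\cap S_b$;
* $J_a$ is the set of products of $N$ elements of $\bigcup_{a\le b<r}G_b\cap S_{b+1}$.

In particular $H_a$ is definable.

Next, the homomorphism $\ell_a:J_a\to\mathfrak j_a/\mathfrak h_{a+1}$ induced by the logarithm is definable. Indeed, for $u\in G_b\cap S_{b+1}$ with $b\ge a$, the class $\ell_a(u)$ is represented by any
$$y\in\mathfrak g_b\cap\mathfrak s_{b+1}\quad\text{with}\quad y\equiv u-1\pmod{\pi^{b+1}}.$$
The element $\log u$ is one such $y$, and two choices differ by an element of $\mathfrak g_{b+1}\cap\mathfrak s_{b+1}\subseteq\mathfrak h_{a+1}$. For general $u\in J_a$, add the classes of its $N$ factors.

The values in (2) are therefore definable. By Lemma 3.2 and §3.2, every element of $D_a$ or $E_a$ is a product of at most $2N^2$ of its generating commutators. So $D_a$, $E_a$ and the graph of $f$ are definable.

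### 3.4. The remaining properties

We have proved (P1).

**(P2), (P3).** The sets in question are $R$-submodules of the socle, so each is $\{0\}$ or $k$. Equations (1) and (2) and Lemma 3.3(c) decide which case occurs in (P2).

**(P4).** Compare the groups attached to $X$ and to another form $X'$. They agree at index $r$. Suppose $\Sigma_{b+1}$ and $D_{b+1}$ agree. Then $J_b$ and $E_b$ agree.

If $X'=X$ on $\log E_b\supseteq[\mathfrak j_b,\mathfrak j_b]$, then $H_b$ agrees by Lemma 3.3(c), and hence so does $D_b$. If also $X'=X$ on $\log D_b\supseteq[\Sigma_{b+1},\mathfrak h_b]$, then $\Sigma_b$ agrees by (1).

By downward induction, every $X'$ that agrees with $X$ on $\log U$ has the same triple $(U,V,W)$. Let $Y_1,\dots,Y_N$ generate the annihilator of $\log U$ in $A^*$. Then $l_i=Y_i\circ\log|_V$. By self-injectivity, the common kernel of the $Y_i$ is $\log U$. This proves (P4).

**(P5).** If $r=1$, take $y_i=0$. Otherwise let the $y_i$ generate $\mathfrak j_1$. Since $\pi y_i\in\mathfrak h_1$, the coordinates of $\kappa$ lie in $k$.

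The group $\Sigma_1$ normalises $\mathfrak j_1$. So for $\sigma,u\in\Sigma_1$, we have $\kappa(\sigma u)=\kappa(\sigma)$ exactly when $u\in G_1$ and $u$ fixes $X|_{\mathfrak j_1}$. Now $\Sigma_1\cap G_1\le J_1$. By (L3) and Lemma 3.3(c), the condition is equivalent to $u\in H_1$.

**(P6).** The set $\mathfrak i=I-1$ is a nilpotent associative algebra. By (L3) and the definition of a Lie family, $P=\exp\mathfrak p$, where
$$\mathfrak p=\{y\in\mathfrak g\cap g\mathfrak ig^{-1}:[y,\mathfrak h_1]\subseteq\mathfrak h_1\cap\ker X\}.$$
This is a Lie subalgebra, so Lemma 3.2(a) applies.

### 3.5. Transfer

Use the formulas of §3.3 over local fields as well. The assertions that they define subgroups and a homomorphism are first-order, and so are (P2)–(P5).

For (P1), use the stronger statements given by Lemma 3.2. Each of $E_a,D_a$ contains the indicated commutators, and consists of products of one element of the preceding group with $2N$ of them. Property (P6) says that every product of $N+1$ commutators is a product of $N$ commutators.

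Quantifying over $c,\nu,a,X$ gives a single sentence, true in all test fields. Lemma 2.1 completes the proof of Proposition 3.1. ∎

## 4. Clifford theory over the finite ring

From now on the field is local and Proposition 3.1 holds. No logarithm is used. The inductions below have length $r$, but they are ordinary arguments about finite groups and place no further condition on $p$.

Fix a non-trivial character $\psi:k\to\mathbb C^\times$. A *pair of level $a$* is a group $H$ with a linear character $\theta$ such that, for some $X$,
$$H=H_a(X),\qquad \theta=\psi\circ f_X\ \text{ on }D_a(X).$$
We say that $X$ *represents* the pair. If $a<r$, then $X$ also represents the *restriction* $(H\cap G_{a+1},\theta|_{H\cap G_{a+1}})$, of level $a+1$. Write $\Sigma_\theta$ for the stabiliser of $(H,\theta)$ in $G$.

**Lemma 4.1.**

(a) *If $X$ represents $(H,\theta)$ at level $a$, then $\Sigma_a(X)=\Sigma_\theta$, and $D_a(X)$ depends only on the pair. For $a=1$, so does $f_X$.*

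(b) *Let $(H,\theta)$ have level $a+1$. Put $J=\Sigma_\theta\cap G_a$ and*
$$H^+=\{u\in J:\theta([u,v])=1\text{ for all }v\in J\}.$$
*The pairs of level $a$ restricting to $(H,\theta)$ are exactly the $(H^+,\theta^+)$, where $\theta^+$ is any linear character extending $\theta$.*

*Proof.* (a) Use downward induction; the case $a=r$ is trivial. The group $\Sigma_\theta$ lies in the stabiliser $\Sigma_{a+1}(X)$ of the restriction. That group normalises $H$, by (P1). An element $\sigma$ of it fixes $\theta$ exactly when $\psi(f([\sigma,h]))=1$ for all $h\in H$. By (P2), this means $\sigma\in\Sigma_a(X)$. The recursion (P1) now determines $D_a(X)$, and (P3) determines $f_X$ when $a=1$.

(b) If $X$ represents $(H,\theta)$ and $\theta=\psi\circ f_X$ on $E_a(X)$, then (a) and (P2) give $H_a(X)=H^+$. So every pair restricting to $(H,\theta)$ has the stated form.

Conversely, let $X$ represent $(H,\theta)$. The character $\theta\cdot(\psi\circ f_X)^{-1}$ of $E_a$ is trivial on $D_{a+1}$. By the first case of (P4), the map $(l_i)_i$ embeds $E_a/D_{a+1}$ in $k^N$. Our character is therefore $\psi\circ\sum\bar\mu_il_i$ for some $\mu$. Replace $X$ by $X_\mu$. It still represents $(H,\theta)$, and now $\theta=\psi\circ f_X$ on $E_a$. Hence $H_a(X)=H^+$.

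For any extension $\theta^+$, the character $\theta^+\cdot(\psi\circ f_X)^{-1}$ of $D_a$ is trivial on $E_a$. In the same way, the second case of (P4) gives a form representing $(H^+,\theta^+)$. ∎

The *type* of $X$ is the tuple $(\Sigma,H,D,f)=(\Sigma_1,H_1,D_1,f_X)$. By (P1) and (P2), $[\Sigma,H]\le\ker f$. Let $\mathcal T$ be the set of types.

For a type with $K\le H$, let $\Theta$ be the set of linear characters of $H$ that equal $\psi\circ f$ on $D$ and are trivial on $K$. If $K\not\le H$, put $\Theta=\varnothing$. Write $\operatorname{Irr}(\Sigma|\theta)$ for the irreducible characters of $\Sigma$ lying over $\theta$, and put $\zeta(\Sigma|\theta;s)=\sum_{\tau\in\operatorname{Irr}(\Sigma|\theta)}\tau(1)^{-s}$.

**Proposition 4.2.**
$$\zeta_{G/K}(s)=\sum_{(\Sigma,H,D,f)\in\mathcal T}[G:\Sigma]^{-1-s}\sum_{\theta\in\Theta}\zeta(\Sigma|\theta;s).\tag{3}$$

*Proof.* Consider triples $(H,\theta,\tau)$, where $(H,\theta)$ has level $a$ and $\tau\in\operatorname{Irr}(\Sigma_\theta|\theta)$. Give such a triple the weight $[G:\Sigma_\theta]^{-1}$. We claim that each $\operatorname{Ind}_{\Sigma_\theta}^G\tau$ is irreducible, and that the triples inducing any given irreducible character have total weight one.

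This is trivial for $a=r$. Take a triple of level $a+1$. The group $H^+$ is normal in $\Sigma_\theta$, and $[H^+,H^+]\le\ker\theta$. So the constituents of $\tau|_{H^+}$ are linear extensions $\theta^+$ of $\theta$. They form one orbit, of size $[\Sigma_\theta:\Sigma_{\theta^+}]$.

By the Clifford correspondence [Is, Theorem 6.11], each such $\theta^+$ has a unique $\tau^+\in\operatorname{Irr}(\Sigma_{\theta^+}|\theta^+)$ inducing $\tau$. By that correspondence and Lemma 4.1(b), the triples $(H^+,\theta^+,\tau^+)$ obtained in this way are exactly those of level $a$, each occurring once. The weights of those obtained from $(H,\theta,\tau)$ sum to $[G:\Sigma_\theta]^{-1}$. This proves the claim.

Now take $a=1$. Since $K$ is normal, $\operatorname{Ind}\tau$ is trivial on $K$ exactly when $K\le\ker\tau$. We show that this forces $K\le H$. If $r=1$, then $K=1$. If $r>1$, then $K\le\Sigma_1\cap G_1\le J_1$ and $[K,J_1]\le K\cap H\le\ker\theta$, so $K\le H$ by (P2).

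The condition $K\le\ker\tau$ is therefore equivalent to $K\le H$ and $\theta|_K=1$. By Lemma 4.1(a), each pair of level one belongs to a unique type. Summing the weighted values $(\operatorname{Ind}\tau)(1)^{-s}$ gives (3). ∎

## 5. Averaging over central characters

The individual characters in $\Theta$ need not be definable. The next lemma shows that the average of $\zeta(\Sigma|\theta;s)$ is determined by commutator words of bounded length.

For a tuple $z=(z_1,\dots,z_{2m})$ in a group, put $w(z)=[z_1,z_2]\cdots[z_{2m-1},z_{2m}]$.

**Lemma 5.1.** *Let $H$ be a normal $p$-subgroup of a finite group $\Sigma$. Let $[\Sigma,H]\le C\le H$, and let $\eta$ be a linear character of $C$ trivial on $[\Sigma,H]$. Let $\Theta$ be the set of its $[H:C]$ extensions to linear characters of $H$.*

*Let $P$ be a Sylow $p$-subgroup of $\Sigma$, and assume that each element of $[P,P]$ is a product of $N$ commutators of elements of $P$. For $z\in P^{2m}$, put $\omega_m(z)=\eta(w(z))$ if $w(z)\in C$, and $\omega_m(z)=0$ otherwise.*

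*Then $\omega_m$ factors through $(P/H)^{2m}$, and*
$$\frac1{[H:C]}\sum_{\theta\in\Theta}\zeta(\Sigma|\theta;s)$$
*depends only on the isomorphism class of $(\Sigma/H,\ P/H,\ \omega_{2N+1})$.*

*Proof.* Factor out $[\Sigma,H]$, so that $H$ is central. Then $w(z)$ depends only on $z$ modulo $H$.

We first show that $\omega_{2N+1}$ determines every $\omega_m$. For smaller $m$, pad the tuple with identity elements. For larger $m$, write $z=(z',z'')$ with $z'\in P^{2N+2}$. If $v^*$ is the reversal of a tuple $v$, then $w(v^*)=w(v)^{-1}$. By hypothesis, some $v\in P^{2N}$ has $\omega_{2N+1}(z',v^*)=1$. For any such $v$ we have $w(z')\in(\ker\eta)w(v)$. Thus
$$\omega_m(z',z'')=\omega_{m-1}(v,z''),$$
and induction applies.

Put $Q=\Sigma/H$ and $S=P/H$. Pushing the central extension out along $\theta$ gives a class $\alpha_\theta\in H^2(Q,\mathbb C^\times)$ of $p$-power order. This class determines $\zeta(\Sigma|\theta;s)$, since $\operatorname{Irr}(\Sigma|\theta)$ corresponds to the simple modules of the twisted group algebra. Restriction to the Sylow subgroup $S$ is injective on $p$-primary cohomology [Br, III.10]. So it suffices to determine the distribution of $\alpha_\theta|_S$ when $\theta$ is uniform in $\Theta$.

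Write $S=\mathcal F/\mathcal R$, with $\mathcal F$ free on the set $S$. By universal coefficients and Hopf's formula [Br, II.5], $H^2(S,\mathbb C^\times)$ is the character group of the finite abelian group
$$M=(\mathcal R\cap[\mathcal F,\mathcal F])/[\mathcal R,\mathcal F].$$
Every element of $M$ is represented by some $w(u)$ with $u\in\mathcal F^{2m}$. Let $z\in P^{2m}$ lift the image of $u$ in $S^{2m}$. Then $w(z)\in H$, and the value of $\alpha_\theta|_S$ on this element of $M$ is $\theta(w(z))$. By orthogonality,
$$\frac1{[H:C]}\sum_{\theta\in\Theta}\theta(w(z))=\omega_m(z).$$
The functions $\omega_m$ thus determine the Fourier transform of the required distribution, and hence the distribution itself. ∎

## 6. Proof of Theorem 2.3

Call $x=(X,y_1,\dots,y_N,g)\in R^{N(N+2)}$ *good* if:

* the $y_i$ satisfy (P5) for $X$;
* $g$ is invertible, and $P=\Sigma_1\cap gIg^{-1}$ is maximal under inclusion among the subgroups of this form.

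This is a definable condition, and every $X$ occurs in a good tuple. Since $I$ is a Sylow $p$-subgroup of $\mathrm{GL}_n(R)$, every $p$-subgroup of $\Sigma_1$ lies in a conjugate of $I$. So for good $x$, the group $P$ is a Sylow $p$-subgroup of $\Sigma_1$.

For good $x$, let $(\Sigma,H,D,f)$ be the type of $X$. Let $Z(x;s)$ be the term of this type in (3), and let $e(x)$ be the number of good tuples of the same type. Then
$$\zeta_{G/K}(s)=\sum_{x\text{ good}}\frac{Z(x;s)}{e(x)}.\tag{4}$$

Attach to $x$ the following cardinalities of definable sets:
$$e(x),\quad|G|,\quad|\Sigma|,\quad|H|,\quad|DK|,\quad|K|,\quad|K\cap H|.$$
Attach also three definable subsets of fixed powers of $k$:
$$\mathcal M=\{(\kappa(\sigma),\kappa(\sigma'),\kappa(\sigma\sigma')):\sigma,\sigma'\in\Sigma\},\qquad\kappa(P),$$
$$\Omega=\{(\kappa(z_1),\dots,\kappa(z_{4N+2}),f(d)):z\in P^{4N+2},\ d\in D,\ w(z)\in dK\}.$$

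**Claim.** *These data determine $Z(x;s)/e(x)$.*

By (P5), $\mathcal M$ is the multiplication table of $\Sigma/H$, and $\kappa(P)$ is its subgroup $P/H$.

The cardinalities decide whether $K\le H$. If not, $Z=0$. Suppose $K\le H$. Since $[H,H]\le\ker f$, the fibre of $\Omega$ over the identity tuple is $f(D\cap K)$. If $\psi$ is non-trivial on this set, then $\Theta$ is empty and again $Z=0$.

Otherwise $\psi\circ f$ extends uniquely to a character $\eta$ of $C=DK$ that is trivial on $K$, and $\Theta$ is the set of extensions of $\eta$ to $H$. By (P6), Lemma 5.1 applies. The function $\omega_{2N+1}$ can be read from $\Omega$: its value at $z$ is $\psi(b)$ if $(\kappa(z),b)\in\Omega$, and is zero if there is no such $b$.

The data therefore determine the average of $\zeta(\Sigma|\theta;s)$ over $\Theta$. Multiplying by $[H:DK]\,[G:\Sigma]^{-1-s}/e(x)$ proves the claim.

Now apply Lemma 2.2 to the condition of being good and to the attached data. It gives $p_0$ and $\phi$, independent of $\nu$. Enlarge $p_0$ so that Proposition 3.1 holds.

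Take two local fields with the same residue field, of characteristic $p>p_0$, and parameters with $\rho_\phi(c)=\rho_\phi(c')$. Use the same $\psi$ for both. For each $\nu$, Lemma 2.2 gives a bijection between their good tuples that preserves all the attached data. By the claim, the two sums (4) agree term by term. ∎
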